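# All moments of the short-interval family of Dirichlet $L$-functions over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Conrey–Farmer–Keating–Rubinstein–Snaith (CFKRS) asymptotic, with a power saving, for the $2k$-th moment of the function field analogue of the Riemann zeta function. It holds for every $k$ and every fixed $q\ge q_0(k)$, in every characteristic. We deduce it from a vanishing theorem that establishes Sawin's cohomological hypothesis in a linear range.

## 1. Introduction

Let $S_{n,q}$ be the set of primitive even Dirichlet characters of $\mathbb F_q[t]$ modulo $t^{n+1}$. Put $t=1/x$, and for monic $f\in\mathbb F_q[x]$ write $\chi(f)$ for $\chi(x^{-\deg f}f)$. Then $L(s,\chi)=\sum_f\chi(f)|f|^{-s}$ satisfies
$$L(s,\chi)=\epsilon_\chi q^{(n-1)(1/2-s)}L(1-s,\bar\chi).$$
These characters are ramified only at infinity, like the characters $m\mapsto m^{it}$ of the integers. Their moments are the analogue of the moments of $\zeta(1/2+it)$, and the recipe of [CFKRS] predicts them.

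### Previous results

* Katz [Ka] proved equidistribution for this family as $q\to\infty$ with $n$ fixed.
* For fixed $q$, second and fourth moments of Dirichlet $L$-functions were evaluated by Tamam [Ta] for prime moduli, and by Andrade and Yiasemides [AY] for more general moduli. Gao and Zhao [GZ] found the order of magnitude of all moments for prime moduli.
* Sawin [S1, S2] evaluated moments of the present family having at most one conjugate factor, in large characteristic. In [S1] he derived all moments from a cohomology vanishing hypothesis, which he left open.
* For quadratic characters and large fixed $q$, all moments were obtained in [BDPW, MPPR]. An extension to characters of any fixed order is announced in [DIPP]. The quadratic case rests on a comparison with the topology of braid groups, which does not apply to our wildly ramified family.

To my knowledge, no asymptotic for the sixth or any higher absolute moment of $S_{n,q}$ was known for any fixed $q$.

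### New results

**Theorem 1.** *For each $k\ge1$ there are $q_0,\delta>0$, depending only on $k$, such that for every prime power $q\ge q_0$ and all purely imaginary $\alpha_1,\dots,\alpha_{2k}$, as $n\to\infty$,*
$$\frac1{|S_{n,q}|}\sum_{\chi\in S_{n,q}}\epsilon_\chi^{-k}\prod_{j=1}^{2k}L(\tfrac12-\alpha_j,\chi)=\mathrm{MT}_n(\alpha)+O_{k,q}(q^{-\delta n}).$$
*Here $\mathrm{MT}_n$ is the CFKRS main term*
$$\mathrm{MT}_n(\alpha)=\sum_{\substack{S\subset\{1,\dots,2k\}\\|S|=k}}\ \prod_{j\notin S}q^{(n-1)\alpha_j}\sum_{\substack{f_1,\dots,f_{2k}\text{ monic}\\ \prod_{S}f_j/\prod_{S^c}f_j\in x^{\mathbb Z}}}\ \prod_{j\in S}|f_j|^{-\frac12+\alpha_j}\prod_{j\notin S}|f_j|^{-\frac12-\alpha_j}.$$

The inner sums are defined by meromorphic continuation, and their poles cancel in the sum over $S$. At $\alpha=0$, the theorem says that the mean of $|L(1/2,\chi)|^{2k}$ is the predicted polynomial in $n$, with all its lower-order terms, up to a power saving.

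Katz constructed a variety $\mathrm{Prim}_n\cong\mathbb G_m\times\mathbb A^{n-1}$ parametrizing $S_{n,q}$. It carries a local system $\mathbb L$ of rank $N=n-1$ whose characteristic polynomials are the $L$-functions. For a dominant weight $\nu$ of $GL_N$, let $V_\nu$ be the associated local system, and put $|\nu|=\sum|\nu_j|$.

**Theorem 2.** *For each $k$ there is $C_k\ge1$ such that, for all primes $p$, all $n\ge2$, all $i\ge 0$ and all dominant $\nu\in[-k,k]^{n-1}$,*
$$H_c^{2n-i}(\mathrm{Prim}_{n,\overline{\mathbb F}_p},V_\nu)\neq0\quad\Longrightarrow\quad|\nu|\le C_k(i+1).$$

Sawin's Hypothesis $\mathrm H(n,r,\tilde r,w)$ [S1, Hypothesis 1.3] concerns the geometrically irreducible summands of the sheaves $(\det\mathbb L)^{-\tilde r}\otimes\bigotimes_{j=1}^{r+\tilde r}\wedge^{d_j}\mathbb L$ that occur in no $\mathbb L^{\otimes a}\otimes\mathbb L^{\vee\otimes b}$ with $a,b\le n-1$. It asserts that their $H^j_c$ vanishes for $j>n+w$.

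**Corollary 3.** *If $r,\tilde r\le k$, then $\mathrm H(n,r,\tilde r,w)$ holds with $w=\lfloor n+1-n/C_k\rfloor$.*

*Proof.* Such a summand lies in some $V_\nu$ with $\nu\in[-k,k]^N$. Since $V_\nu$ is a summand of $\mathbb L^{\otimes a}\otimes\mathbb L^{\vee\otimes b}$ with $a+b=|\nu|$, we have $|\nu|\ge n$. Apply Theorem 2. ∎

*Proof of Theorem 1.* Put $B=(k+2)^{k+1}$. By [S1, Theorem 1.4], if $n>\max(2k+1,5)$ and $\mathrm H(n,k,k,w)$ holds, then the asymptotic holds with error $O(q^{(w-n)/2}B^nn^{2k})$. By Corollary 3 we may take $\delta=1/(4C_k)$ and $q_0=(2B)^{4C_k}$. ∎

We do not make $C_k$ explicit. The theorem does not cover small $q$, and it does not give the conjectured square-root error.

### Method

Our plan resembles that of Farb and Wolfson [FW], which builds on [EVW]. An arithmetic statistic is written as a trace on twisted étale cohomology. Finite generation for configuration spaces controls the top degrees, and Betti number bounds control the rest. For our family the Betti bounds are in [S1], so what is missing is the stable part.

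We use nearby cycles to replace $\mathrm{Prim}_n$ by a space of configurations of $N$ points on the line. A simple point is labelled by $W=\wedge^k\overline{\mathbb Q}_\ell^{\,2k}$, and a double point imposes quadratic relations on $W$. In cohomological codegree $i$, only $O(i+1)$ points can do anything else. The rest are governed by one fixed Koszul complex, whose homology is finitely generated.

Several ideas come from elsewhere. The auxiliary group $GL_{2k}$ is the Howe duality of [BG]. Controlling all homology through the ring $H_0$ is the strategy of [EVW]. Our sheaves resemble the factorizable perverse sheaves of [KS]. The logarithmic derivative in Lemma 3.2 is adapted from [S2].

## 2. Tools

We may assume $k\ge2$. Implied constants depend only on $k$. Varieties are over $\mathbb F=\overline{\mathbb F}_p$ and coefficients are $\Lambda=\overline{\mathbb Q}_\ell$. Functors are derived, and Tate twists are ignored. We write $H_c^{\ge j}$ for $\bigoplus_{j'\ge j}H_c^{j'}$.

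### Representations

Put $E=\Lambda^{2k}$, $G=GL(E)$, $W=\wedge^kE$ and $\varpi=(1^k,0^k)$. A *polynomial action of degree $a$* on a complex $K$ is an action of the semisimple algebra spanned by $G$ in $\operatorname{End}(E^{\otimes a})$. It gives a decomposition $K=\bigoplus_\lambda S_\lambda E\otimes K_\lambda$. We say that $\lambda$ *occurs* in $K$ if $K_\lambda\ne0$.

Put $\operatorname{dist}_s(\lambda)=\|\lambda-s\varpi\|_1$. We use three standard facts.

**(F1)** If $\lambda$ occurs in $S_\mu E\otimes D$, with $D$ polynomial of degree $a$, then $\lambda\supset\mu$. Hence $\operatorname{dist}_{s+m}(\lambda)\le\operatorname{dist}_s(\mu)+a+km$.

**(F2)** If $K[s]\in{}^pD^{\le0}(X)$ and $X'\to X$ is quasi-finite, then $H^j_c(X',K)=0$ for $j>s+\dim X'$. This follows from the support condition defining ${}^pD^{\le0}$.

**(F3)** If $\lambda$ occurs in $H_c^{\ge j}(X,K)$ and $X\to S$ is a morphism, then $\lambda$ occurs in $H_c^{\ge j-2\dim S}$ of some closed fibre. This is the Leray spectral sequence.

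### Symmetric powers

Let $\mathcal M_a$ be the space of monic polynomials of degree $a$, and let $\pi:\mathbb A^a\to\mathcal M_a$ be the quotient by $\mathfrak S_a$. For a vector space $D$ put
$$\mathcal S_a(D)=(D^{\otimes a}\otimes\pi_*\Lambda)^{\mathfrak S_a}.$$
Then $\mathcal S_a(D)[a]$ is perverse. A basis of $D$ splits $\mathcal S_a(D)$ into weight summands, which are the direct images of $\Lambda$ under the finite multiplication maps $\prod_j\mathcal M_{d_j}\to\mathcal M_a$.

These sheaves *factorize*. On coprime pairs, multiplication $\mathcal M_a\times\mathcal M_b\to\mathcal M_{a+b}$ is étale, and $\mathcal S_{a+b}(D)$ pulls back to $\mathcal S_a(D)\boxtimes\mathcal S_b(D)$.

Write $\mathcal E=\mathcal S_a(E)$, with $a$ understood. Write $\mathcal W_s$ for the restriction of $\mathcal S_s(W)$ to squarefree polynomials. Its stalk is a tensor product of copies of $W$, one for each root.

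### Nearby cycles

Let $\mathcal L(f)$ be the Artin–Schreier sheaf of a function $f$ on $X$. Define
$$\Psi_fK=R\Psi\bigl(K\otimes\mathcal L(f/\varepsilon)\bigr),$$
the nearby cycles at $\varepsilon=0$ on $X\times\mathbb A^1_\varepsilon$. By [Il, §4], this functor is perverse t-exact and commutes with smooth pullback and proper pushforward. It also satisfies
$$\mathbb D\Psi_f=\Psi_{-f}\mathbb D,\qquad \Psi_{f\boxplus g}(K\boxtimes K')=\Psi_fK\boxtimes\Psi_gK'.$$

**Lemma 2.1.**

1. *If $X$ is smooth, $\Psi_f\Lambda$ is supported on the critical locus of $f$.*
2. *On $\mathbb A^2$ we have $\Psi_{\sigma\tau}\Lambda=\delta_0[-2]$, with trivial inertia action.*
3. *Let $\mathbb G_m$ act on an affine space $M$ with positive weights. Let $K$ be equivariant and let $f$ have weight $n>0$. Suppose $H_c^{>j}(M,\Psi_fK)=0$. Then $H_c^{>j}(M,K\otimes\mathcal L(f))=0$, and $H_c^j(M,K\otimes\mathcal L(f))$ is the space of coinvariants of an open subgroup of inertia on $H^j_c(M,\Psi_fK)$.*

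*Proof.* By [La, Théorème 1.3.1.2], the extension by zero of $\mathcal L(\sigma/\varepsilon)$ is universally locally acyclic over the $\varepsilon$-line. Thus $\Psi_\sigma\Lambda=0$, and (1) follows by smooth pullback.

For (2), compactify the $\tau$-line and put $\tau'=1/\tau$. The extension by zero of $\mathcal L(\sigma/(\tau'\varepsilon))$ is universally locally acyclic over the $(\tau',\varepsilon)$-plane, hence over the $\varepsilon$-line. So there are no nearby cycles at $\tau=\infty$, and by (1) they are supported at the origin. Now push forward to the $\sigma$-line, where the direct image of our sheaf is $\delta_0[-2]$.

For (3), we prove the dual statement, about the lowest degree of ordinary cohomology. Substituting $\varepsilon=t^n$ leaves $\Psi_f$ unchanged and replaces inertia by an open subgroup $\mathcal I$. Give $t$ weight one. The direct image $K'$ of $K\otimes\mathcal L(f/t^n)$ from $M\times\mathbb G_m$ to $M\times\mathbb A^1$ is equivariant. For a contracting action, the cohomology of an equivariant complex is its stalk at the fixed point [Sp]. Applying this on $M\times\mathbb A^1$ and on $M\times\{0\}$ gives
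$$R\Gamma(M,K\otimes\mathcal L(f))\otimes R\Gamma(\mathbb G_m,\Lambda)\cong K'_0\cong R\Gamma\bigl(\mathcal I,R\Gamma(M,\Psi_fK)\bigr).$$
Compare lowest degrees. ∎

## 3. From characters to configurations

We recall Katz's construction [Ka, §§2–4]. Let $\Gamma$ be the group of series $1+c_1x^{-1}+\cdots$ modulo $x^{-n-1}$. The Artin–Hasse exponential identifies $\Gamma$ with a product of truncated Witt groups, indexed by the $m\le n$ prime to $p$. Let $\widehat\Gamma$ be a second copy of this product.

Witt multiplication and the Artin–Schreier–Witt sheaves give a rank one sheaf $\mathcal U$ on $\widehat\Gamma\times\Gamma$. It is multiplicative in each variable and induces a perfect pairing over each finite field.

Let $n_0$ be the prime-to-$p$ part of $n$, and let $\beta$ be the first Witt coordinate of the $n_0$-th factor of $\widehat\Gamma$. Then $\{\beta=0\}$ is the annihilator of $\{1+cx^{-n}\}$, and $\mathrm{Prim}_n=\{\beta\ne0\}$. The $!$-direct image of $\mathcal U(\chi,1-z/x)$ along $z\in\mathbb A^1$ is $\mathbb L[-1]$. By Poincaré duality, its inverse gives $\mathbb L^\vee[-1]$.

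Scaling $x^{-1}$ by $t$ multiplies the $m$-th Witt vector by the Teichmüller lift of $t^m$. So $\mathbb G_m$ acts on $\mathrm{Prim}_n$, the sheaf $\mathbb L$ is equivariant, and $\beta$ has weight $n_0$. Put $\mathcal X=\{\beta=1\}\cong\mathbb A^N$. The action map $\mathbb G_m\times\mathcal X\to\mathrm{Prim}_n$ is a finite étale cover, so
$$H_c^{2n-i}(\mathrm{Prim}_n,V_\nu)\ne0\quad\Longrightarrow\quad H_c^{\ge2N-i}(\mathcal X,V_\nu)\ne0.\tag{3.1}$$
For $n\ge4$, the geometric monodromy group of $\mathbb L$ contains $SL_N$ [Ka, Theorem 5.1]. Using the same cover, this also holds on $\mathcal X$.

For a Laurent series in $x^{-1}$, let $[\,\cdot\,]_+$ be its polynomial part and $\operatorname{res}$ its coefficient of $x^{-1}$. For $|h|\le km$ put
$$Y_{m,h}=\mathcal M_{km+h}\times\mathcal M_m^k,\qquad\varphi_y=\frac{x^{-h}A}{g_1\cdots g_k}\quad\text{for }y=(A,g_1,\dots,g_k).$$
Write $\varphi_y=1+c_1x^{-1}+\cdots$. We regard $\mathcal E$ as a sheaf on $Y_{m,h}$ through $A$.

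Fix $h$ with $|h|\le kN$, and set
$$Y=Y_{N,h},\qquad M=\mathcal M_N\times Y,\qquad f(\omega,y)=\operatorname{res}(\omega\varphi_y).$$
Scaling all roots acts on $M$ with positive weights, and $f$ has weight $n$.

For dominant $\nu\in[-k,k]^N$, let $\lambda(\nu)$ be the transpose of the partition $\nu+(k^N)$. Counting boxes gives $\operatorname{dist}_N(\lambda(\nu))=|\nu|$.

**Lemma 3.1.** *Summing over dominant $\nu\in[-k,k]^N$ with $\sum\nu_j=h$, we have*
$$H_c^{j+\dim Y}(M,\mathcal E\otimes\mathcal L(f))\cong\bigoplus_\nu S_{\lambda(\nu)}E\otimes H^j_c(\mathcal X,V_\nu).$$

*Proof.* We compute $R\Gamma_c(\mathcal X\times Y,\mathcal E\otimes\mathcal U(\chi,\varphi_y))$ in two ways. By Künneth, the direct image on $\mathcal X$ is
$$\wedge^{kN+h}(E\otimes\mathbb L)\otimes(\det\mathbb L)^{-k}[-\dim Y].$$
By the dual Cauchy identity, this is $\bigoplus_\nu S_{\lambda(\nu)}E\otimes V_\nu[-\dim Y]$.

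The variety $\mathcal X$ is a coset of $\{\beta=0\}$, and a nontrivial multiplicative sheaf has no cohomology. So the direct image on $Y$ is supported on $c_1=\dots=c_N=0$. There it equals $\mathcal E\otimes\mathcal L(\gamma c_n)[-2N]$ for a constant $\gamma\ne0$, which scaling removes.

Finally, if $\omega=x^N+w_1x^{N-1}+\dots+w_N$, then $f=c_n+w_1c_N+\dots+w_Nc_1$. So the direct image of $\mathcal E\otimes\mathcal L(f)$ on $Y$ is the same complex. ∎

Put $\mathcal P=\Psi_f\mathcal E[\dim Y]$, so that $\mathcal P[N]$ is perverse on $M$.

**Lemma 3.2.** *The complex $\mathcal P$ is supported on*
$$Z=\{g_1=\dots=g_k=\omega,\ \ A\mid\omega^{2k},\ \ \varphi_y=1+O(x^{-n})\}.$$
*If $Z_0\subset Z$ is the locus $\varphi_y=1$, then $\dim(Z\setminus Z_0)\le n-n/k$.*

*Proof.* Split $\mathcal E$ into weight summands. By Lemma 2.1(1), we must find the critical points of $f$ after substituting $A=A_1\cdots A_{2k}$.

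Differentiating in $\omega$ gives $\varphi_y=1+O(x^{-n})$, so $\omega\varphi_y=\omega+O(x^{-1})$. Differentiating in $A_j$ then gives $\operatorname{res}(\omega\xi/A_j)=0$ whenever $\deg\xi<\deg A_j$. The same holds for $g_j$. Thus at a critical point
$$A_j\mid\omega\quad\text{and}\quad g_j\mid\omega\quad\text{for all }j.\tag{3.2}$$
This proves the first claim.

On $Z\setminus Z_0$, let $z$ run over the nonzero roots of $\omega$, with multiplicities $m_z$. Then $\varphi_y=\prod_z(1-z/x)^{e_z}$, where $|e_z|\le km_z$ and not all $e_z$ vanish. Stratify by the integers $(m_z,e_z)$.

Write $e_z=p^ae'_z$ with $a$ maximal, and put $n'=\lceil n/p^a\rceil$. Then
$$\prod_z(1-z/x)^{e'_z}=1+O(x^{-n'}).\tag{3.3}$$
Its logarithmic derivative gives $\sum_ze'_zz^j=0$ for $1\le j<n'$. By Vandermonde, at least $n'$ roots have $p\nmid e'_z$. Each of these has $m_z\ge b:=\lceil p^a/k\rceil$. So there are at most $N-n'(b-1)$ distinct nonzero roots.

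The tangent equations of (3.3) are $\sum_ze'_zz^{j-1}dz=0$ for $1\le j<n'$. They have rank $n'-1$. The stratum therefore has dimension at most
$$N-n'(b-1)-(n'-1)=n-n'b\le n-n/k.\qquad∎$$

Projection identifies $Z_0$ with $\Omega=\{\omega\in\mathcal M_N:x^{|h|}\mid\omega^k\}$. Let $P$ be the restriction of $\mathcal P$ to $\Omega$. Then $P[N]\in{}^pD^{\le0}$.

## 4. Local structure

For $y\in Y_{m,h}$ put $B_y=x^{|h|}g_1\cdots g_k$. Since $B_y\varphi_y$ is a polynomial, $\operatorname{res}(\theta\varphi_y)$ depends only on the polynomial $\theta$ modulo $B_y$. Define the *local model*
$$M_{m,h}=\{\theta:\deg\theta<km+|h|\}\times Y_{m,h},\qquad\mathcal P_{m,h}=\Psi_{\operatorname{res}(\theta\varphi_y)}\mathcal E\,[\dim Y_{m,h}].$$
It does not depend on $N$, and $\mathcal P_{m,h}[km+|h|]$ is perverse.

A *chart* is a variety of factorizations
$$\omega=\omega_0\omega_1\cdots\omega_r\omega_*\in\Omega$$
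into pairwise coprime monic factors of degrees $m,2,\dots,2,s$, with $\omega_*$ squarefree and $x^{|h|}\mid\omega_0^k$. Charts are étale over $\Omega$. On a chart put
$$y_0=(x^h\omega_0^k,\omega_0,\dots,\omega_0),\qquad y_c=(\omega_c^k,\omega_c,\dots,\omega_c)\quad(c=1,\dots,r,*).\tag{4.1}$$
For $0\le c\le r$, let $\pi_c=(\omega\bmod B_{y_c},\,y_c)$ be the resulting map to a local model.

Suppose that a simple root $z$ of $\omega/\omega_0$ is chosen étale locally. The factor $(x-z)^k$ of $A$ is prime to its cofactor. By factorization of $\mathcal E$, the group $G$ acts on $P$ through this factor alone. We call this the *action at $z$*. Actions at distinct roots commute. The local models and $\mathcal W_s$ have such actions too.

**Proposition 4.1.** *If $|h|+k(m+2r)\le N$, then on the chart*
$$P\cong\pi_0^*\mathcal P_{m,h}\otimes\bigotimes_{c=1}^r\pi_c^*\mathcal P_{2,0}\otimes\mathcal W_s,$$
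*compatibly with $G$ and with the actions at roots. If $m=r=0$, inertia acts trivially on $P$ over the chart.*

*Proof.* Multiplication
$$\mathcal M_N\times Y_{m,h}\times Y_{2,0}^r\times Y_{s,0}\to M$$
is étale along the section (4.1), and there $\mathcal E$ becomes an external product. We compute near this section.

*The simple roots.* By (3.2), every weight of the action at a simple root has all entries at most $1$. The only irreducible polynomial representation of degree $k$ with this property is $W$.

Let $P^+\subset P$ be the summand of weight $s\varpi$ for the action on the last factor. Order the roots of $\omega_*$, and fix a highest weight vector $w\in W$. There is a unique $G^s$-equivariant isomorphism $P^+\otimes W^{\otimes s}\to P$ that is the inclusion on $P^+\otimes w^{\otimes s}$. By uniqueness it descends to an isomorphism $P^+\otimes\mathcal W_s\cong P$.

To compute $P^+$, replace $Y_{s,0}$ by $\mathcal M_s^{2k}$ with the constant sheaf. Its coordinates are $A_1,\dots,A_k,g_1,\dots,g_k$, and $\varphi_{y_*}=\prod_jA_j/g_j$. By (3.2), only the point $A_j=g_j=\omega_*$ contributes above the section.

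*Separating the variables.* For a polynomial $\eta$ and series $\varphi,\varphi'\in1+O(x^{-1})$, we have
$$\operatorname{res}(\eta\varphi\varphi')=\operatorname{res}(\eta\varphi)+\operatorname{res}([\eta\varphi]_+\varphi').$$
Define
$$\theta_0=\omega,\quad \theta_{c+1}=[\theta_c\varphi_{y_c}]_+,\qquad \eta_1=\theta_{r+1},\quad \eta_{j+1}=[\eta_jA_j/g_j]_+.$$
Write $A_j-g_j=\sum_{l<s}\sigma_{jl}x^l$ and $\tau_{jl}=\operatorname{res}(x^l\eta_j/g_j)$. Repeated use of the identity gives
$$f=\sum_{c=0}^r\operatorname{res}(\theta_c\varphi_{y_c})+\sum_{j,l}\sigma_{jl}\tau_{jl}.$$
So both $f$ and the sheaf are pulled back along
$$\Pi=\bigl((\theta_c\bmod B_{y_c},\,y_c)_c,\ \sigma,\ \tau\bigr)$$
from $M_{m,h}\times M_{2,0}^r\times\mathbb A^{2ks}$.

*Smoothness of $\Pi$ along the section.* The $y_c$ and $\sigma$ are part of a coordinate system, so we may fix them at their values on the section. Then all $\theta_c$ and $\eta_j$ equal $\omega$. The remaining map is
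$$(\omega,g_1,\dots,g_k)\mapsto\bigl((\omega\bmod B_{y_c})_c,\ (\operatorname{res}(x^l\omega/g_j))_{j,l}\bigr).$$

The first component does not involve the $g_j$. It is smooth by the Chinese remainder theorem, since the $B_{y_c}$ are coprime and have total degree at most $N$.

The derivative of the second component in $g_j$, at $g_j=\omega_*$, is
$$\xi\mapsto\bigl(-\operatorname{res}(x^l\,(\omega/\omega_*)\,\xi/\omega_*)\bigr)_l.$$
This is invertible, because the residue pairing modulo $\omega_*$ is perfect and $\omega/\omega_*$ is a unit modulo $\omega_*$. Hence $\Pi$ is smooth.

Smooth pullback, Künneth and Lemma 2.1(2) now give
$$P^+\cong\pi_0^*\mathcal P_{m,h}\otimes\bigotimes_{c\ge1}\pi_c^*\mathcal P_{2,0}.$$
The shift $[-2ks]$ cancels $[\dim Y_{s,0}]$. These isomorphisms are étale local and natural in the factors of $\mathcal E$, so they respect the stated actions. They also respect inertia, which gives the last assertion. ∎

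## 5. Double roots and the Koszul complex

Let
$$\Theta=\{(g,v):g\in\mathcal M_2,\ \deg v<2k-2,\ \gcd(g,v)=1\}.$$
Embed $\Theta$ in $M_{2,0}$ by $\theta=gv$ and $y=(g^k,g,\dots,g)$. Since $k\ge2$, each $\pi_c$ with $c\ge1$ factors through $\Theta$. Put $\mathcal Q=\mathcal P_{2,0}|_\Theta$.

As in Lemma 3.2, $\mathcal P_{2,0}$ is supported where $A=\prod g_j$ and every $g_j$ divides $\theta$. Inside this set, $\Theta$ is the open subset where $\theta/g_1$ is prime to $A$. Hence $\mathcal Q[2k]$ is perverse. Kernels and images in the next two paragraphs are taken in this shifted perverse category.

Let $j:\Theta^\circ\to\Theta$ be the locus where $g$ is squarefree. Its complement is a smooth connected divisor. The proof of Proposition 4.1, with $\theta$ in place of $\omega$ and only the factor $\omega_*=g$, gives
$$j^*\mathcal Q\cong\mathcal W_2=(\operatorname{Sym}^2W\otimes\Lambda)\oplus(\wedge^2W\otimes\mathrm{sgn}).$$

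The object $j_*\mathrm{sgn}=j_!\mathrm{sgn}$ is simple. The object $j_*\Lambda$ has length two, with socle $\Lambda$. So the image of $\mathcal Q\to j_*j^*\mathcal Q$ is
$$(I\otimes j_*\Lambda)\oplus(I'\otimes\Lambda)\oplus(\wedge^2W\otimes j_*\mathrm{sgn})\tag{5.1}$$
for some $G$-stable decomposition $\operatorname{Sym}^2W=I\oplus I'$. Let $\mathcal Q'$ be the kernel, which is the largest subobject of $\mathcal Q$ supported on the divisor. Put
$$R=\operatorname{Sym}(W)/(I),\qquad\mathrm{Kos}=\operatorname{Sym}(W)\otimes\wedge^\bullet I.$$
Here $\mathrm{Kos}$ is the Koszul complex, with $W$ in internal degree $1$ and $I$ in internal degree $2$.

### The model sheaves

A partial matching $\mu$ of $\{1,\dots,s\}$ defines a diagonal $\Delta_\mu\subset\mathbb A^s$, on which matched coordinates agree. Form the complex of sheaves whose term in degree $t$ is
$$\bigoplus_{|\mu|=t}\det(\Lambda^\mu)\otimes(I^*)^{\otimes\mu}\otimes(W^*)^{\otimes\{\text{unmatched points}\}}\otimes\Lambda_{\Delta_\mu}.$$
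Its differential adds an edge, using restriction of sheaves and the map $W^*\otimes W^*\to I^*$.

Let $\mathcal G_s$ be the $\mathfrak S_s$-invariants of its direct image on $\mathcal M_s$, and put $\mathcal K_s=\mathbb D(\mathcal G_s)[-2s]$. These complexes have the following properties.

* $\mathcal K_s[s]$ is perverse, because the term in degree $t$ is a sum of constant sheaves on smooth varieties of dimension $s-t$.
* The $\mathcal K_s$ factorize, and restrict to $\mathcal W_s$ on the squarefree locus. The pullback of $\mathcal K_2$ to $\Theta$ is (5.1).
* Dualizing term by term gives
$$\mathcal H^t(\mathcal K_s)=\mathrm{mult}_*\bigl(\mathcal S_{s-2t}(W)\boxtimes\mathcal J_t\bigr),\tag{5.2}$$
where $\mathrm{mult}(\omega,g)=\omega g^2$ and $\mathcal J_t=(I^{\otimes t}\otimes\mathrm{sgn}\otimes\pi_*\Lambda)^{\mathfrak S_t}$.
* Since the $\Delta_\mu$ are affine spaces, $R\Gamma(\mathcal M_s,\mathcal G_s)$ is dual to $\mathrm{Kos}_s$. Thus
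$$H_c^{2s-i}(\mathcal M_s,\mathcal K_s)=H_i(\mathrm{Kos})_s.\tag{5.3}$$

A *progression* is a set
$$T=\{\omega\in\mathcal M_s:\omega\equiv c\bmod\mathfrak m\}$$
with $c$ prime to $\mathfrak m$. We allow $\mathfrak m=1$. Let $T^u\subset T$ be the open set of cube-free polynomials with at most $u$ double roots.

**Lemma 5.1.** *Suppose $\deg\mathfrak m\le s-2u$. Let $K$ be a perverse sheaf on $T^u$ with a $G$-action and, over $T^0$, actions at the roots. Let $D$ be a polynomial representation. Suppose that $K\cong D\otimes\mathcal K_s[\dim T]$, compatibly with these actions, both on all of $T^0$ and étale locally on $T^u$. Then there is a $G$-equivariant isomorphism $K\cong D\otimes\mathcal K_s[\dim T]$ on $T^u$.*

*Proof.* Near a point with $r$ double roots, the map to $\mathcal M_2^r$ recording the quadratic factors is smooth, because $\deg\mathfrak m\le s-2r$. There $\mathcal K_s$ is the pullback of $\mathcal K_2^{\boxtimes r}$, tensored with a local system.

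So both $K$ and $D\otimes\mathcal K_s[\dim T]$ are perverse subobjects of the direct image of $D\otimes\mathcal W_s[\dim T]$ from $T^0$. It suffices to show that these subobjects agree locally.

On a small connected étale neighbourhood, they differ by an automorphism of $D\otimes\mathcal W_s$ over the squarefree locus. This automorphism commutes with the actions at all roots. The squarefree locus is connected, so by Schur's lemma the automorphism is $\gamma\otimes1$ for a constant $\gamma\in GL(D)$. It therefore preserves $D\otimes\mathcal K_s[\dim T]$. ∎

We do not need to compute $I$. Katz's monodromy theorem supplies enough information.

**Lemma 5.2.** *For all large $N$ we have $R_N\cong S_{N\varpi}E$. Consequently, every $\lambda$ occurring in $H_*(\mathrm{Kos})_s$ has $\operatorname{dist}_s(\lambda)=O(1)$.*

*Proof.* Take $h=0$, $T=\mathcal M_N$ and $N$ large. On a chart with $m=0$ and $r=1$, the map $\pi_1$ to $\Theta$ is smooth. So Proposition 4.1 shows that $P[N]$ is perverse on $T^1$.

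By Lemma 5.1, its image in the direct image from $T^0$ is $\mathcal K_N[N]$. The kernel is supported in dimension $N-1$. Both $T\setminus T^1$ and $Z\setminus Z_0$ have dimension at most $N-2$. By (F2) and (5.3),
$$H_c^{2N}(M,\mathcal P)\cong H_c^{2N}(T^1,P)\cong H_c^{2N}(T^1,\mathcal K_N)\cong R_N.$$

This group is a quotient of $H_c^{2N}(T^0,P)$, so inertia acts trivially on it. Lemmas 2.1(3) and 3.1 give
$$R_N\cong\bigoplus_{\sum\nu_j=0}S_{\lambda(\nu)}E\otimes H_c^{2N}(\mathcal X,V_\nu).$$
The last factor is the space of monodromy coinvariants. The monodromy group contains $SL_N$, so only $\nu=0$ contributes. This proves the first claim.

By Noetherianity, $H_*(\mathrm{Kos})$ is a finitely generated $R$-module. Suppose it is generated in internal degrees at most $m_0$. Then $H_*(\mathrm{Kos})_s$ is a quotient of
$$\bigoplus_{m\le m_0}R_{s-m}\otimes H_*(\mathrm{Kos})_m.$$
Now (F1) bounds $\operatorname{dist}_s(\lambda)$ in terms of $k$ and $I$. Since $\operatorname{Sym}^2W$ is multiplicity-free, there are only finitely many possible $I$. So the bound depends only on $k$. ∎

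## 6. The model on a progression

**Proposition 6.1.** *Let $T\subset\mathcal M_s$ be a progression whose modulus has degree $e$, and let $u>i\ge0$. If $\lambda$ occurs in $H_c^{\ge2s-i}(T^u,\mathcal K_s)$, then $\operatorname{dist}_s(\lambda)=O(i+e+1)$.*

*Proof.* We prove the bound on three spaces in turn.

*Step 1: polynomials with roots in an open set.* Let $U\subset\mathbb A^1$ be nonempty and open, and let $\mathcal M_s(U)$ consist of the polynomials with all roots in $U$. The group $H_c^{\ge2s-i}(\mathcal M_s(U),\mathcal K_s)$ is dual to $H^{\le i}(\mathcal M_s(U),\mathcal G_s)$. We compute the latter by the spectral sequence of the defining complex.

The variety $\Delta_\mu\cap U^s$ is a product of copies of $U$, one for each block of $\mu$, where a block is an edge or an unmatched point. By Künneth, its cohomology splits according to which blocks carry $H^1(U)$. Let $J\subset\{1,\dots,s\}$ be the union of those blocks. In total degree at most $i$, we have $|J|\le2i$.

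The differential $d_1$ joins two unmatched points. It vanishes if both lie in $J$, since $H^2(U)=0$. It enlarges $J$ if exactly one does.

Filter by $m=|J|$. In the associated graded complex, $d_1$ acts only outside $J$. After taking $\mathfrak S_s$-invariants and dualizing, each graded piece is $\mathrm{Kos}_{s-m}$ tensored with a graded polynomial representation of degree $km$. Lemma 5.2 and (F1) give $\operatorname{dist}_s(\lambda)=O(i+1)$.

*Step 2: the whole progression.* Suppose $\lambda$ occurs in $H_c^{\ge2s-i}(T,\mathcal K_s)$. We always have $\operatorname{dist}_s(\lambda)\le2ks$, so we may assume
$$s-2(i+1)\ge e\dim W.$$
Let $U$ be the complement of the roots of $\mathfrak m$. Let $\rho:\mathcal M_s(U)\to H=(\mathbb F[x]/\mathfrak m)^\times$ be reduction.

For $t\le i+1$, split the factor $\mathcal S_{s-2t}(W)$ in (5.2) into weight summands. Each has a polynomial variable of some degree $d\ge e$ that carries the constant sheaf. The map $\mathcal M_d(U)\to H$ is a trivial affine-space bundle. After translating in $H$ by the other variables, $\rho$ becomes a projection. So $\rho_!\mathcal H^t(\mathcal K_s)$ has constant cohomology sheaves.

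For $t\ge i+2$, the complex $\rho_!\mathcal H^t(\mathcal K_s)[-t]$ lies in degrees at most $2(s-t)+t\le2s-i-2$. It follows that $R^j\rho_!\mathcal K_s$ is a unipotent local system for every $j\ge2s-i$.

Take the largest $j$ for which $\lambda$ occurs in $R^j\rho_!\mathcal K_s$. Then $j\ge2s-i$. A nonzero unipotent local system on $H$ has nonzero $H_c^{2e}$, and this term survives in the Leray spectral sequence. So $\lambda$ occurs in $H_c^{j+2e}(\mathcal M_s(U),\mathcal K_s)$, and Step 1 applies.

*Step 3: the open set $T^u$.* Let $T^\infty$ be the cube-free locus. Since $\dim(T^\infty\setminus T^u)\le s-u-1$ and $u>i$, (F2) shows that $\lambda$ occurs in $H_c^{\ge2s-i}(T^\infty,\mathcal K_s)$.

Let $\mathcal N$ be the direct image of $\Lambda$ under the finite map $\{(\omega,z):(x-z)^3\mid\omega\}\to T$. Wedging with the unit section gives a complex
$$\Lambda\to\mathcal N\to\wedge^2\mathcal N\to\cdots.$$
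Checking stalks shows that it resolves the extension by zero of $\Lambda$ from $T^\infty$.

Let $T_t$ parametrize $\omega\in T$ together with $t$ ordered distinct roots of multiplicity at least $3$. The sheaf $\wedge^t\mathcal N$ is a summand of the $!$-direct image of $\Lambda$ from $T_t$. Hence $\lambda$ occurs in $H_c^{\ge2s-i-t}(T_t,\mathcal K_s)$ for some $t$.

Stratify $T_t$ by the multiplicities of the marked roots, and pass to a stratum where $\lambda$ occurs. There $\omega=\omega_0\omega'$, where $\omega_0$ is the part of $\omega$ at the marked roots and $m=\deg\omega_0\ge3t$. The stratum has dimension at most $s-m+t$. So (F2) gives $m-2t\le i$, and hence $m\le3i$.

Now fix the marked roots and $\omega'\bmod\omega_0$. These data vary in dimension $O(i)$. Each nonempty fibre is a progression in $\mathcal M_{s-m}$ with modulus $\mathfrak m\omega_0$, and on it
$$\mathcal K_s\cong(\mathcal K_m)_{\omega_0}\otimes\mathcal K_{s-m}.$$
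The first factor is polynomial of degree $km$ and lies in cohomological degrees $[0,m]$. We conclude by (F3), Step 2 and (F1). ∎

## 7. Proof of Theorem 2

Suppose $H_c^{2n-i}(\mathrm{Prim}_n,V_\nu)\ne0$. Put $\lambda=\lambda(\nu)$ and $h=\sum\nu_j$. We must show $\operatorname{dist}_N(\lambda)=O(i+1)$.

Since $|\nu|\le kN$, we may assume $i+1\le\epsilon N$ for a sufficiently small $\epsilon=\epsilon(k)>0$. By (3.1) and Lemmas 3.1 and 2.1(3), $\lambda$ occurs in $H_c^{\ge2N-i}(M,\mathcal P)$. By Lemma 3.2 and (F2), it occurs in $H_c^{\ge2N-i}(\Omega,P)$.

### Step 1: isolate the root zero and the roots of high multiplicity

Write $\omega=\omega_0\omega'$, where $\omega_0$ is the part of $\omega$ at $0$ and at all roots of multiplicity at least $3$. Stratify $\Omega$ by $m=\deg\omega_0$.

Let $S_m\subset\mathcal M_m$ be the closed set of those $\omega_0$ whose nonzero roots all have multiplicity at least $3$ and which satisfy $x^{|h|}\mid\omega_0^k$. It has dimension at most $m/3$. The stratum is, up to a finite bijection, the set of pairs $(\omega_0,\omega')$ with $\omega_0\in S_m$ and with $\omega'$ cube-free and prime to $x\omega_0$.

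This stratum has dimension at most $N-2m/3$. By (F2), $\lambda$ occurs on a stratum with $m\le3i/2$. In particular, $|h|\le km=O(i)$.

Put $u=\lfloor N/(4k)\rfloor$. Let $X$ be the open part of this stratum where $\omega'$ has at most $u$ double roots. Its complement is negligible by (F2). Since $P[N]|_X\in{}^pD^{\le0}$, it has a perverse cohomology sheaf $\mathcal F$ such that $\lambda$ occurs in $H_c^{\ge N-i}(X,\mathcal F)$.

Let $\mathcal B$ parametrize $\omega_0\in S_m$ together with a unit modulo $x^{|h|+1}\omega_0^k$. Let $\rho:X\to\mathcal B$ record $\omega_0$ and the class of $\omega'$. The map $\pi_0$ factors through $\rho$.

Cover $X$ by restrictions of charts with $r\le u$. Because $\epsilon$ is small,
$$|h|+1+(k+1)m+2kr\le N.$$
So Proposition 4.1 applies. The same inequality shows that
$$(\rho,\pi_1,\dots,\pi_r):\ \text{chart}\longrightarrow\mathcal B\times\Theta^r$$
is smooth. Indeed, with $\omega_0,\dots,\omega_r$ fixed, it records unit multiples of the residues of $\omega_*$ to coprime moduli of total degree at most $\deg\omega_*$.

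External product with a perverse sheaf is t-exact, and smooth pullback is t-exact up to shift. Hence on every such chart
$$\mathcal F\cong\rho^*\mathcal D\otimes\bigotimes_{c=1}^r\pi_c^*\mathcal Q\otimes\mathcal W_{\deg\omega_*}.\tag{7.1}$$
Here $\mathcal D$ is a shift of a perverse cohomology sheaf of the pullback of $\mathcal P_{m,h}$ to $\mathcal B$. It is the same for all charts, and it is polynomial of degree $km+h$.

### Step 2: filter by double roots

Let $X_d$ parametrize points of $X$ together with a factorization $\omega'=g^2\omega''$, where $g\in\mathcal M_d$. The map $\kappa_d:X_d\to X$ is finite.

Over a chart, $X_d$ is a disjoint union of pieces indexed by the $d$-element subsets $C\subset\{1,\dots,r\}$. The piece indexed by $C$ maps by a universal homeomorphism onto the locus where the $\omega_c$ with $c\in C$ are squares.

Let $j$ be the inclusion in $X_d$ of the locus where $\omega''$ is squarefree. Define
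$$\widetilde{\mathcal F}_d={}^p\mathcal H^0\kappa_d^!\mathcal F,\qquad\mathcal F_d=\operatorname{im}\bigl(\widetilde{\mathcal F}_d\to j_*j^*\widetilde{\mathcal F}_d\bigr).$$
On the piece indexed by $C$, Künneth gives the following descriptions.

* $\widetilde{\mathcal F}_d$ is (7.1) with $\mathcal Q$ replaced by $\mathcal Q'$ for $c\in C$.
* $\mathcal F_d$ is obtained by also replacing $\mathcal Q$ by $\mathcal Q/\mathcal Q'=\mathcal K_2$ for $c\notin C$.

Let $F^d\subset\mathcal F$ be the image of the adjunction map $\kappa_{d*}\widetilde{\mathcal F}_d\to\mathcal F$. On charts, $F^\bullet$ is the tensor product of the two-step filtrations $\mathcal Q\supset\mathcal Q'$. So it is a finite decreasing filtration with $F^0=\mathcal F$.

Both $F^d/F^{d+1}$ and $\kappa_{d*}\mathcal F_d$ are quotients of $\kappa_{d*}\widetilde{\mathcal F}_d$, and their kernels agree on charts. They are therefore isomorphic.

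Thus $\lambda$ occurs in $H_c^{\ge N-i}(X_d,\mathcal F_d)$ for some $d$. Since $\dim X_d\le N-d$, (F2) gives $d\le i$.

### Step 3: restrict to a progression

Put $s=N-m-2d$. Fibre $X_d$ by fixing $\omega_0$, $g$, and the class of $\omega''$ modulo
$$\mathfrak m=x^{|h|+1}(\omega_0g^2)^k.$$
Both the dimension of the base and $\deg\mathfrak m$ are $O(i+1)$. Each nonempty fibre is $T^{u-d}$ for a progression $T\subset\mathcal M_s$.

The restriction of $\mathcal F_d$ to a fibre lies in ${}^pD^{\le0}$. By (F3), there are a fibre and a perverse cohomology sheaf $K$ of this restriction such that $\lambda$ occurs in
$$H_c^{\ge N-O(i+1)}(T^{u-d},K).$$

Order the roots of $g$. On the fibre, the map $\rho$ and the maps $\pi_c$ with $c\in C$ are constant. By Step 2 and factorization, $K$ is étale locally isomorphic to $D\otimes\mathcal K_s[\dim T]$. Here $D$ is a cohomology group of one fixed stalk of $\mathcal D\boxtimes\mathcal Q'^{\boxtimes d}$. It is polynomial of degree $k(m+2d)+h=O(i)$.

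All of $T^0$ lifts to the single chart with $r=d$ and $\omega_*=\omega''$. So the isomorphism also holds on all of $T^0$. Every operation used above is functorial and étale local, so these isomorphisms respect the actions at the roots of $\omega''$.

Since $\epsilon$ is small, $\deg\mathfrak m\le s-2(u-d)$. Lemma 5.1 gives
$$K\cong D\otimes\mathcal K_s[\dim T]\quad\text{on }T^{u-d}.$$

We have $\dim T=s-O(i+1)$. So for some $i'=O(i+1)$, the type $\lambda$ occurs in
$$D\otimes H_c^{\ge2s-i'}(T^{u-d},\mathcal K_s).$$
For small $\epsilon$ we have $u-d>i'$. Proposition 6.1 and (F1) now give
$$|\nu|=\operatorname{dist}_N(\lambda)=O(i+1).$$
This proves Theorem 2, and with it Corollary 3 and Theorem 1. ∎
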